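\documentclass[12pt]{amsart}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\OO}{\mathsf{O}}
\newcommand{\SO}{\mathsf{SO}}
\newcommand{\Aff}{\mathsf{Aff}}
\newcommand{\Cl}{\mathsf{Cl}}
\newcommand{\Ad}{\mathsf{Ad}}
\newcommand{\bG}{\overline{\Gamma}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\cd}{cd}

\title[Dimension of complete affine manifolds]
{Critical Exponents and the Dimension of Complete Affine Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

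\begin{document}

\begin{abstract}
Let $\Gamma$ be a torsionfree discrete subgroup of $\OO(p,q)$, and let
$\delta^*$ be the uniform growth rate of its orbits. We show that $\Gamma$
has a classifying space of dimension at most $(1+\delta^*)q$. This
inequality is optimal in every rank, and it requires no hypothesis on
cusps or on the injectivity radius. Consequently, a finitely generated
fundamental group of a complete flat manifold of signature $(p,q)$ is
virtually an extension of a group of dimension at most $3q$ by a
polycyclic group. If the manifold is closed and $p>2q$, the group has an
infinite abelian normal subgroup. Similar statements hold for $\GL(n,\R)$
and for arbitrary complete affine manifolds.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

A {\em complete affine manifold\/} is a quotient $M=\R^n/\Gamma$, where
$\Gamma\subset\Aff(\R^n)$ acts freely and properly discontinuously.
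Milnor~\cite{Milnor} asked whether $\Gamma$ must be virtually polycyclic.
Margulis~\cite{Margulis} found counterexamples, the flat Lorentz
$3$-manifolds whose geodesic flow is studied by
Goldman-Labourie~\cite{GL}. For closed $M$ the question is the
{\em Auslander conjecture\/}~\cite{Auslander}. It was proved by
Fried-Goldman~\cite{FG} for $n=3$, by Goldman-Kamishima~\cite{GK} for
Lorentz manifolds, and by Abels-Margulis-Soifer~\cite{AMS2,AMS3} in
signature $(n-2,2)$ and for $n\le 6$.

The linear holonomy of a Margulis spacetime defines a hyperbolic surface,
which carries the topology of the spacetime. In general, once a polycyclic
normal subgroup is divided out, a locally symmetric space takes the place
of this surface. The usual way to restrict $\Gamma$ is to compare its
cohomological dimension with the dimension of that space
(see~\cite{AMS3}). In signature $(p,q)$ this gives the bound $pq$. Here we
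show that the space always has the homotopy type of a complex of
dimension at most $3q$.

Let $S$ be a maximal connected semisimple subgroup of the Zariski closure
of $\Gamma$. Let $k(\Gamma)$ be the largest number of eigenvalues of
modulus $\ne1$, counted with multiplicity, of the linear part of an element
of $S$. The {\em geometric dimension\/} of a group is the least dimension
of an aspherical CW-complex with that fundamental group.

\begin{theorem}\label{thm:affine}
Let $\Gamma\subset\Aff(\R^n)$ be finitely generated and properly
discontinuous. Then $\Gamma$ has normal subgroups $\Delta\subset\Gamma_1$,
with $\Delta$ polycyclic and $\Gamma_1$ of finite index, such that:
\begin{itemize}
\item The geometric dimension of $\Gamma_1/\Delta$ is at most $2k(\Gamma)$.
\item If the linear part of $\Gamma$ lies in $\OO(p,q)$, this dimension is
at most $\frac32k(\Gamma)$, and hence at most $3q$.
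\end{itemize}
\end{theorem}

The linear part need not be reductive or preserve volume, and the quotient
need not be compact. For $q=1$ the bound agrees with the reduction of flat
Lorentz manifolds to dimension three stated in \cite[\S2]{GL}. A product of
$q$ Margulis spacetimes shows that $3q$ cannot be replaced by anything
smaller than $q$.

\begin{corollary}\label{cor:closed}
Let $M$ be a closed complete flat manifold of signature $(p,q)$. Then
$\pi_1(M)$ has a polycyclic normal subgroup of Hirsch length at least
$p-2q$. If $p>2q$, it has an infinite abelian normal subgroup. The same
holds for any closed complete affine $n$-manifold, with $n-2k(\pi_1M)$ in
place of $p-2q$.
\end{corollary}

Theorem~\ref{thm:affine} comes from an inequality for arbitrary discrete
linear groups, which is our main result. For $g\in\GL(n,\R)$ with singular
values $\sigma_i$, put
\begin{equation*}
|g| \;:=\; \tfrac12\sum_i|\log\sigma_i|.
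\end{equation*}
This defines an invariant distance on the symmetric spaces of $\GL(n,\R)$
and $\OO(p,q)$. For $\OO(p,1)$ it is the hyperbolic distance. The
{\em critical exponent\/} $\delta$ of a discrete subgroup is the
exponential growth rate of the number of orbit points in a ball with fixed
center. The {\em uniform exponent\/} $\delta^*$ is defined in the same way,
but the center may vary with the radius. Always
$\delta\le\delta^*\le2\delta$.

\begin{theorem}\label{thm:main}
Let $\Gamma$ be a torsionfree discrete subgroup of $G$.
\begin{itemize}
\item If $G=\OO(p,q)$, the geometric dimension of $\Gamma$ is at most
\begin{equation*}
(1+\delta^*)\,q\;\le\;(1+2\delta)\,q.
\end{equation*}
\item If $G=\GL(n,\R)$, it is at most
$(1+\frac12\delta^*)\,n\le(1+\delta)\,n$.
\end{itemize}
\end{theorem}

The bound $(1+\delta^*)q$ is attained for every $q$ and every positive
integer $\delta^*$, and the coefficient $2$ of $\delta$ cannot be lowered.
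Examples are given in \S\ref{sec:orbits}.

For $q=1$, Kapovich~\cite{Kapovich} bounded the homological dimension of
$\Gamma$ relative to its cusps by $1+\delta$. He used the natural maps of
Besson-Courtois-Gallot~\cite{BCG}. Connell-McReynolds-Wang~\cite{CMW1,CMW2}
extended the method to higher rank, under hypotheses on the injectivity
radius or on the growth of a conformal density. We borrow from~\cite{CMW1}
the idea of applying Morse theory to the logarithm of the total mass of
such a density.

Their estimates add up the smallest eigenvalues of the Hessians of
individual Busemann functions. For $\GL(n,\R)$, such a Hessian may have a
kernel whose dimension is quadratic in $n$. We estimate the averaged
Hessian instead, and show that directions of small curvature contribute
little to the variance of the gradient. The proof embeds the tangent space
in a module over a Clifford algebra.

To deduce Theorem~\ref{thm:affine}, we show by a volume count that
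properness on $\R^n$ forces $\delta\le1$.

We do not prove the Auslander conjecture. Corollary~\ref{cor:closed}
produces a polycyclic normal subgroup, but does not show that it has finite
index, and it gives no information when $p$ is close to $q$.

\section{Orbits in the space of inner products}\label{sec:orbits}

The group $\GL(n,\R)$ acts on positive definite symmetric matrices by
$g\cdot P=gPg^t$. Since
\begin{equation*}
e^{|g|}\;=\;|\det g|^{-1/2}\max_{0\le j\le n}\|\Lambda^jg\|,
\end{equation*}
we have $|gh|\le|g|+|h|$. Therefore $d(g\cdot I,h\cdot I):=|g^{-1}h|$ is an
invariant distance. Its closed balls are compact.

In this section and in \S\ref{sec:morse}, $G$ denotes $\GL(n,\R)$, or
$\OO(p,q)$ in its standard form, or a connected semisimple subgroup of
$\GL(n,\R)$ stable under transposition. Let $\fp$ be the space of symmetric
matrices in its Lie algebra. The symmetric space of $G$ is
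\begin{equation*}
Y\;:=\;G\cdot I\;=\;\exp\fp,
\end{equation*}
and its geodesics through $I$ are the curves $e^{2tH}$ with $H\in\fp$. Let
$k$ be the largest rank of a matrix in $\fp$. If $G\subset\OO(p,q)$, every
element of $\fp$ has the form
\begin{equation}\label{eq:block}
\widehat h\;:=\;\begin{pmatrix}0&h\\h^t&0\end{pmatrix},
\qquad h\in\R^{p\times q},
\end{equation}
so that $k\le2q$.

Suppose a group $\Gamma$ acts freely and properly discontinuously on $Y$,
each of its elements acting as some element of $G$. Let $N(P,R)$ be the
number of points of the orbit $\Gamma\cdot I$ within distance $R$ of $P$.
Define
\begin{equation*}
\delta:=\limsup_{R\to\infty}\frac{\log N(I,R)}{R},\qquad
\delta^*:=\limsup_{R\to\infty}\ \sup_{P\in Y}\frac{\log N(P,R)}{R}.
\end{equation*}
A ball of radius $R$ which contains an orbit point lies in the ball of
radius $2R$ about that point. Hence $N(P,R)\le N(I,2R)$, and
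\begin{equation}\label{eq:double}
\delta\;\le\;\delta^*\;\le\;2\delta\;<\;\infty.
\end{equation}

The distance $d$ is not smooth. We replace it with the Bhattacharyya
distance between centered Gaussian measures:
\begin{equation*}
b(P,Q)\;:=\;\tfrac12\log\det\tfrac{P+Q}{2}
-\tfrac14\log\det P-\tfrac14\log\det Q.
\end{equation*}
This function is $\GL(n,\R)$-invariant, and
$b(I,g\cdot I)=\frac12\sum_i\log\cosh(\log\sigma_i)$. Thus
\begin{equation}\label{eq:compare}
d-\tfrac n2\log2\;\le\;b\;\le\;d.
\end{equation}

\begin{lemma}\label{lem:derivatives}
Let $Q=e^{2X}$ with $X\in\fp$, and let $y:=-\tanh X$. For $H\in\fp$, the
function $\beta(t):=b(e^{2tH},Q)$ satisfies
\begin{equation*}
\beta'(0)=\tfrac12\tr(yH),\qquad
\beta''(0)=\tfrac12\big(\tr H^2-\tr(yHyH)\big).
\end{equation*}
Each derivative of positive order of $H\mapsto b(e^{2H},Q)$ is bounded
independently of $Q$ on a fixed neighborhood of $0$.
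\end{lemma}

\begin{proof}
Put $x:=(I+Q)^{-1}=\frac12(I+y)$. Then
\begin{equation*}
b(e^{2H},Q)-b(I,Q)\;=\;\tfrac12\log\det\big(I+x(e^{2H}-I)\big)-\tfrac12\tr H.
\end{equation*}
The last assertion follows because $\|x\|\le1$. Expanding to second order
gives $\beta'(0)=\tr(xH)-\frac12\tr H$ and
$\beta''(0)=2\tr\big(xH(I-x)H\big)$. Now substitute $x=\frac12(I+y)$.
\end{proof}

The matrix $y$ is symmetric, has operator norm less than $1$, and has rank
at most $k$. In particular $\beta''(0)\ge0$, so $b(\cdot,Q)$ is convex. If
$G\subset\OO(p,q)$, then $y$ has the form~\eqref{eq:block}, because $\tanh$
is odd.

Here are the extremal examples for Theorem~\ref{thm:main}. Let
$\Gamma\subset\OO(mq,q)$ be a product of $q$ torsionfree cocompact lattices
of $\SO(m,1)^0$. Its orbit lies in the product $(\mathsf H^m)^q\subset Y$,
where $d$ is the sum of the hyperbolic distances. This product is the fixed
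set of the finite group $\{\pm I\}^q$. If $T$ is a finite nonempty subset of
the orbit, then
\begin{equation*}
\{P\in Y\mid b(P,Q)\le R\text{ for all }Q\in T\}
\end{equation*}
is compact, convex and invariant under this finite group. When nonempty, it
therefore meets $(\mathsf H^m)^q$. By~\eqref{eq:compare} we may compute
$\delta^*$ using centers in $(\mathsf H^m)^q$, so $\delta^*=m-1$. The
geometric dimension of $\Gamma$ is $mq=(1+\delta^*)q$.

Next, a product of $q$ parabolic groups $\Z^m\subset\SO(m+1,1)$ has
$\delta=m/2$ and dimension $mq=2\delta q$. Letting $m$ grow shows that the
coefficient $2$ is optimal. Finally, a lattice in the positive diagonal
subgroup of $\GL(n,\R)$ has $\delta=0$ and dimension $n$.

\section{From growth to dimension}\label{sec:morse}

The essential step is the following statement of linear algebra, which is
proved in the appendix. We write $\|\cdot\|_2$ for the Hilbert-Schmidt norm
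and $\EE$ for expectation.

\begin{lemma}\label{lem:clifford}
Let $z$ be a random real $p\times q$ matrix whose operator norm is almost
surely less than $1$, and let $s\ge0$. Suppose that every $h$ in a linear
subspace $W\subset\R^{p\times q}$ satisfies
\begin{equation*}
\|h\|_2^2-\EE\,\tr\big((z^th)^2\big)\;\le\;s\;\EE\,\big(\tr z^th\big)^2 .
\end{equation*}
Then $\dim W\le(1+s)\,\EE\,\|z\|_2^2$.
\end{lemma}

\begin{proposition}\label{prop:morse}
Let $G,Y,k$ and $\Gamma$ be as in \S\ref{sec:orbits}. Then
$\Gamma\backslash Y$ has the homotopy type of a CW-complex of dimension at
most $(1+\frac12\delta^*)k$. If $G\subset\OO(p,q)$, this bound improves to
$\frac12(1+\delta^*)k$.
\end{proposition}

\begin{proof}
Fix $s>\delta^*$ and consider the $\Gamma$-invariant function
\begin{equation*}
F(P)\;:=\;\sum_{Q\in\Gamma\cdot I}e^{-s\,b(P,Q)}
\end{equation*}
on $Y$. Choose $s'$ with $\delta^*<s'<s$. There is a constant $C$ such that
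$N(P,R)\le Ce^{s'R}$ for all $P\in Y$ and $R\ge0$. Let $D$ be the distance
from $P$ to the orbit. By~\eqref{eq:compare},
\begin{equation*}
F(P)\;\le\;2^{ns/2}\sum_{j\ge\lfloor D\rfloor}N(P,j+1)\,e^{-sj}
\;\le\;C'e^{-(s-s')D}.
\end{equation*}
Thus $f:=-\log F$ is a proper function on $\Gamma\backslash Y$, and it is
bounded below. By Lemma~\ref{lem:derivatives} it is smooth, and the series
may be differentiated term by term.

Let $P$ be a critical point of $f$. Translate $P$ and the orbit by an
element of $G$ so that $P$ becomes $I$. Give each point $Q$ of the
translated orbit a probability proportional to $e^{-s\,b(I,Q)}$. The matrix
$y$ of Lemma~\ref{lem:derivatives} is then random. Since the first
derivative of $F$ vanishes, the Hessian of $f$ in the direction $H\in\fp$
equals
\begin{multline}\label{eq:hessian}
s\,\EE\,\beta''(0)-s^2\,\EE\,\beta'(0)^2\\
=\;\frac s2\Big(\tr H^2-\EE\,\tr(yHyH)-\frac s2\,\EE\,(\tr yH)^2\Big).
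\end{multline}
Let $W\subset\fp$ be a subspace on which this form is nonpositive. Apply
Lemma~\ref{lem:clifford} to the $n\times n$ matrix $z=y$, with $s/2$ in
place of $s$. As $\|y\|_2^2\le k$, we obtain
\begin{equation*}
\dim W\;\le\;(1+s/2)\,k.
\end{equation*}

If $G\subset\OO(p,q)$, write $y=\widehat z$ and $H=\widehat h$. Then
\begin{equation*}
\tr H^2=2\|h\|_2^2,\qquad
\tr(yHyH)=2\tr\big((z^th)^2\big),\qquad
\tr yH=2\tr z^th .
\end{equation*}
So~\eqref{eq:hessian} is nonpositive exactly when $h$ satisfies the
inequality in Lemma~\ref{lem:clifford}. Since $\|z\|_2^2\le k/2$, in this
case
\begin{equation*}
\dim W\;\le\;(1+s)\,k/2.
\end{equation*}

Let $m$ be the integer part of the bound in the proposition. Take $s$ so
close to $\delta^*$ that these inequalities give $\dim W\le m$. Then at
every point, either $df\ne0$ or the Riemannian Hessian of $f$ is positive
definite on a subspace of codimension at most $m$. This is an open
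condition on $2$-jets, so it persists on a neighborhood of $f$ in the
strong $C^2$ topology. Morse functions are dense in that topology
(\cite[Chapter~6]{Hirsch}). Hence there is a Morse function $\tilde f$,
with $|\tilde f-f|<1$, all of whose critical points have index at most $m$.
Its sublevel sets are compact. By \cite[Theorem~3.5]{MilnorMorse},
$\Gamma\backslash Y$ has the homotopy type of a CW-complex with one
$j$-cell for each critical point of index $j$.
\end{proof}

The space $Y$ is contractible. Theorem~\ref{thm:main} therefore follows
from Proposition~\ref{prop:morse} and~\eqref{eq:double}, since $k\le2q$ for
$\OO(p,q)$ and $k=n$ for $\GL(n,\R)$.

\section{Complete affine manifolds}\label{sec:affine}

Let $\Gamma\subset\Aff(\R^n)$ be finitely generated and properly
discontinuous. The identity component of its real Zariski closure is a
semidirect product $L\ltimes U$, where $U$ is unipotent and $L$ is
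connected and reductive. The group $L$ fixes a point, which we take as the
origin.

By Mostow~\cite{Mostow}, the groups in a finite chain of reductive real
algebraic subgroups of $\GL(n,\R)$ can be made stable under transposition
by a single change of basis. We may therefore assume that $L$ is stable
under transposition. In the pseudo-Riemannian case we may also assume that
$L$ lies in the standard $\OO(p,q)$.

Put $S:=[L,L]$, and let $Y=S\cdot I$ be its symmetric space. The integer
$k$ attached to $S$ in \S\ref{sec:orbits} is at most $k(\Gamma)$. Consider
the projections
\begin{equation*}
L\ltimes U\xrightarrow{\ \ell\ }L\xrightarrow{\ \Ad\ }\Ad(S).
\end{equation*}
By Selberg's lemma, $\Gamma$ has a normal subgroup
$\Gamma_1\subset L\ltimes U$ of finite index whose image $\bG$ in $\Ad(S)$
is torsionfree. The group $\Gamma_1$ is Zariski dense in $L\ltimes U$. Let
$\Delta$ be the kernel of $\Gamma_1\to\bG$.

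The kernel of $\Ad\circ\ell$ is the largest solvable normal subgroup of
$L\ltimes U$. Hence $\Delta$ is solvable and normal in $\Gamma$. Like every
discrete solvable group of real matrices, it is polycyclic
(\cite[Chapter~III]{Raghunathan}).

A theorem of Auslander (\cite[Theorem~8.24]{Raghunathan}) concerns the
image of a discrete subgroup of a Lie group in the quotient by a closed
connected solvable normal subgroup. It says that the closure of this image
has solvable identity component. We apply it to the radical of
$L\ltimes U$, which has finite index in the kernel of $\Ad\circ\ell$. It
shows that the closure of $\bG$ has a solvable Lie algebra. By Zariski
density this is an ideal in a semisimple Lie algebra, so it is zero. Thus
$\bG$ is discrete, and it acts freely and properly discontinuously on $Y$.

\begin{proposition}\label{prop:growth}
The action of $\bG$ on $Y$ has critical exponent $\delta\le1$.
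\end{proposition}

The proof forms long products of elements of about the same size and
counts volumes, much as in the proof of Ruelle's entropy inequality. Two
lemmas prepare for it.

Write $L=KAN$ for an Iwasawa decomposition, with $K=L\cap\OO(n)$. Let $M$
be the centralizer of $A$ in $K$, and let $N^-$ be opposite to $N$. The Lie
algebra of $A$ splits as $\fa_S\oplus\mathfrak z$, where $\fa_S$ is tangent
to $S$ and $\mathfrak z$ is central. Each $g\in L$ lies in $Ke^{\mu(g)}K$
for a unique
\begin{equation*}
\mu(g)\;=\;\mu_S(g)+\zeta(g)\;\in\;\fa_S^+\oplus\mathfrak z,
\end{equation*}
where $\fa_S^+$ is the closed Weyl chamber. The map $\zeta$ is a
homomorphism. We extend $\mu,\mu_S$ and $\zeta$ to $L\ltimes U$ by
composing with $\ell$.

The first lemma is a form of the finite correction argument of
Abels-Margulis-Soifer~\cite{AMS1}. Quint~\cite{Quint} used that argument to
count products in discrete groups.

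\begin{lemma}\label{lem:correction}
There are a finite set $\Phi\subset\Gamma_1$ and a compact set
$\Omega\subset AN$ with the following property. For all $g\in L$ and
$u\in K$, there exist $\phi\in\Phi$ and $u'\in K$ such that
\begin{equation*}
g\,\ell(\phi)\,u\;\in\;u'\,e^{\mu(g)}\,\Omega .
\end{equation*}
\end{lemma}

\begin{proof}
The Bruhat cell $N^-MAN$ is Zariski open in $L$, and $\ell(\Gamma_1)$ is
Zariski dense. So for each $(v,u)\in K\times K$, some $\phi\in\Gamma_1$
puts $v\ell(\phi)u$ in this cell. Since $K\times K$ is compact, we can
choose $\phi$ in a fixed finite set $\Phi$ so that $v\ell(\phi)u=\nu\pi$,
where $\nu$ and $\pi$ lie in fixed compact subsets of $N^-$ and $MAN$.

Write $g=v'av$ with $a=e^{\mu(g)}$ and $v,v'\in K$. Then
\begin{equation*}
g\,\ell(\phi)\,u\;=\;v'\,(a\nu a^{-1})\,a\,\pi .
\end{equation*}
Conjugation by $a$ does not expand $N^-$. Hence $a\nu a^{-1}=v''\pi'$, with
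$v''\in K$ and $\pi'$ in a fixed compact subset of $AN$. Conjugation by
$a^{-1}$ does not expand $AN$. Hence $(a^{-1}\pi'a)\pi=w\omega$, with
$w\in M$ and $\omega$ in a fixed compact set $\Omega\subset AN$. Take
$u'=v'v''w$.
\end{proof}

For a real number $\lambda$, write $\lambda^+:=\max(\lambda,0)$.

\begin{lemma}\label{lem:volume}
Let $\lambda_1,\dots,\lambda_n$ be real numbers with sum zero, and let
$\kappa,D\ge1$. There is a closed ball $B\subset\R^n$, centered at the
origin, with the following property.

Let $h_1,\dots,h_m$ be any number of affine maps with lower triangular
linear parts. Suppose that all their coefficients have absolute value at
most $D$, and that the $i$-th diagonal entry of each lies in
$[e^{\lambda_i-\kappa},e^{\lambda_i+\kappa}]$. Then $h:=h_m\cdots h_1$
satisfies
\begin{equation*}
\vol\big(hB\cap e^{4n\kappa m}B\big)\;\ge\;
\exp\Big(-m\sum_i\lambda_i^+-2n\kappa m\Big).
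\end{equation*}
\end{lemma}

\begin{proof}
For $x\in\R^n$ put $x(j):=h_j\cdots h_1(x)$. Define $R_1,\dots,R_n$
recursively by $R_i:=D(1+R_1+\dots+R_{i-1})$, and consider the conditions
\begin{equation}\tag{$*_i$}
|x_i(j)|\;\le\;R_i\,e^{4i\kappa j}\qquad\text{for }0\le j\le m .
\end{equation}
Condition $(*_i)$ involves only $x_1,\dots,x_i$. Fix $x_1,\dots,x_{i-1}$
satisfying the first $i-1$ conditions. We claim that $(*_i)$ holds for all
$x_i$ in an interval of length at least $e^{-m(\lambda_i^++\kappa)}$.

Put $\tau:=4(i-1)\kappa$. We have
\begin{equation*}
x_i(j)\;=\;c_j\,x_i(j-1)+w_j,\qquad |w_j|\le R_ie^{\tau j},
\end{equation*}
where $c_j$ is the $i$-th diagonal entry of $h_j$ and $w_j$ does not depend
on $x_i$.

If $\lambda_i\le\tau+2\kappa$, then $c_j\le e^{\tau+3\kappa}$. For
$|x_i|\le1$ this gives
\begin{equation*}
|x_i(j)|\;\le\;(1+jR_i)\,e^{(\tau+3\kappa)j}\;\le\;R_i\,e^{(\tau+4\kappa)j}.
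\end{equation*}

If $\lambda_i>\tau+2\kappa$, then $c_j\ge e^{\tau+1}$. In this case impose
$|x_i(m)|\le1$. This confines $x_i$ to an interval of length
$2/(c_1\cdots c_m)$, which is at least $e^{-m(\lambda_i+\kappa)}$. The
numbers $t_j:=|x_i(j)|e^{-\tau j}$ satisfy $t_m\le1$ and
$t_{j-1}\le(t_j+R_i)/e$. Hence $t_j\le R_i$ for all $j$. The claim follows
in both cases.

By Fubini's theorem, the set $E$ of points satisfying all $n$ conditions
has volume at least $\exp(-m\sum_i\lambda_i^+-n\kappa m)$. Let $B$ contain
$\prod_i[-R_i,R_i]$. Then $E\subset B$ and $hE\subset e^{4n\kappa m}B$.
Finally $\det h\ge e^{-n\kappa m}$, since the $\lambda_i$ sum to zero.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:growth}]
The linear parts of $NU$ form a unipotent group normalized by the split
torus $A$. Thus, in a suitable orthonormal basis, the linear parts of $ANU$
are lower triangular. The diagonal entries of an element of $e^XNU$ are
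$e^{\chi_i(X)}$, where $\chi_1,\dots,\chi_n$ are the weights of $A$. For
$X\in\fa_S$ these weights sum to zero, and
\begin{equation*}
r(X)\;:=\;\sum_i\chi_i(X)^+\;=\;|e^X|
\end{equation*}
is a norm on $\fa_S$. The image in $\bG$ of $\gamma\in\Gamma_1$ moves
$I\in Y$ a distance $r(\mu_S(\gamma))$.

Fix $X\in\fa_S^+$. Let $\Sigma\subset\Gamma_1$ contain one representative
of each coset of $\Delta$ on which $r(\mu_S-X)\le1$. This set is finite
because $\bG$ is discrete. We shall prove that
\begin{equation}\label{eq:shell}
\#\Sigma\;\le\;C\,e^{r(X)},
\end{equation}
with $C$ independent of $X$. The set $\{X\in\fa_S^+\mid r(X)\le R\}$ is
covered by polynomially many unit balls centered in it, so
\eqref{eq:shell} implies $\delta\le1$. The constants $C_1,C_2$ below are
also independent of $X$ and of the representatives.

We first group letters into blocks whose central parts cancel. A
{\em block\/} is a sequence
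\begin{equation*}
\big(\gamma_1,\dots,\gamma_l,\ (\gamma_1')^{-1},\dots,(\gamma_l')^{-1}\big),
\end{equation*}
where the $\gamma_i$ lie in $\Sigma$ and the $\gamma_i'$ are a
rearrangement of them. There are at most $(l+1)^{\#\Sigma}$ rearrangement
classes in $\Sigma^l$. By the Cauchy-Schwarz inequality there are at least
$(\#\Sigma)^{2l}(l+1)^{-\#\Sigma}$ blocks. Fix $l$ so large that this
number is at least $(\#\Sigma/2)^{2l}$.

Put $X^*:=\mu_S(e^{-X})$, so that $r(X^*)=r(X)$. On $\Sigma^{-1}$ we have
$r(\mu_S-X^*)\le1$. The sum of $\zeta$ over a block is zero. Hence the sum
of $\mu$ over a block lies in $\fa_S$, within distance $2l$ of $l(X+X^*)$.

Concatenate $m$ blocks to obtain a word $(\alpha_1,\dots,\alpha_J)$ of
length $J=2lm$. Start with $u_0=I$. By Lemma~\ref{lem:correction}, choose
successively $\phi_j\in\Phi$ and $u_j\in K$ such that
$\eta_j:=\alpha_j\phi_j$ satisfies
\begin{equation}\label{eq:step}
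\ell(\eta_j)\,u_{j-1}\;\in\;u_j\,e^{\mu(\alpha_j)}\,\Omega .
\end{equation}
Associate to the word the element $g:=\eta_J\cdots\eta_1$ of $\Gamma_1$.

We claim that at most $C_1^J$ words give the same $g$. Indeed,
\eqref{eq:step} gives $\ell(g)\in u_JAN$, so $g$ determines $u_J$. By
\eqref{eq:step} again, the image of $\alpha_J$ in $\Ad(S)$ lies in the left
translate of a fixed compact set by $\Ad(u_Je^{X^*})$. Since $\bG$ is
discrete, there are boundedly many possibilities for this image. The image
determines $\alpha_J$, because distinct elements of $\Sigma^{-1}$ lie in
distinct cosets of $\Delta$. So there are at most $C_1$ possibilities for
the pair $(\alpha_J,\phi_J)$. Now repeat the argument with $\eta_J^{-1}g$,
using $X$ or $X^*$ according to the position of the letter. This proves the
claim. We have thus constructed at least
\begin{equation*}
\big(\#\Sigma/2C_1\big)^{2lm}
\end{equation*}
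distinct elements $g$.

Each of them factors as $g=u_J\,h_m\cdots h_1$, where
\begin{equation*}
h_j\;:=\;u_{2lj}^{-1}\ \eta_{2lj}\cdots\eta_{2l(j-1)+1}\ u_{2l(j-1)}
\;\in\;ANU .
\end{equation*}
The coefficients of these affine maps are bounded by a number $D$ which
depends on $\Sigma$ and $l$, but not on $m$ or on the word. By
\eqref{eq:step}, their diagonal entries satisfy the hypothesis of
Lemma~\ref{lem:volume} with
\begin{equation*}
\lambda_i=l\,\chi_i(X+X^*),\qquad\kappa=C_2\,l .
\end{equation*}
Moreover $\sum_i\lambda_i^+=l\,r(X+X^*)\le2l\,r(X)$. Let $B$ be the ball
given by that lemma. Since $u_J$ is orthogonal,
\begin{equation*}
\vol\big(gB\cap e^{4n\kappa m}B\big)\;\ge\;e^{-2lm\,r(X)-2n\kappa m}.
\end{equation*}

As $\Gamma$ acts properly, there is a number $c(B)$ such that each point of
$\R^n$ lies in $gB$ for at most $c(B)$ elements $g\in\Gamma$. Summing over
the elements constructed above gives
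\begin{equation*}
\big(\#\Sigma/2C_1\big)^{2lm}\,e^{-2lm\,r(X)-2n\kappa m}
\;\le\;c(B)\,\vol(B)\,e^{4n^2\kappa m}.
\end{equation*}
The ball $B$ does not depend on $m$. Take roots of order $2lm$ and let
$m\to\infty$. The result is
\begin{equation*}
\#\Sigma\;\le\;2C_1\,e^{(n+2n^2)C_2}\,e^{r(X)},
\end{equation*}
which is~\eqref{eq:shell}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:affine}]
By Proposition~\ref{prop:growth} and~\eqref{eq:double}, the action of
$\bG=\Gamma_1/\Delta$ on $Y$ has $\delta^*\le2$. Apply
Proposition~\ref{prop:morse} with $G=S$. The aspherical manifold
$\bG\backslash Y$ has the homotopy type of a complex of dimension at most
$2k(\Gamma)$, and at most $\frac32k(\Gamma)$ when $S\subset\OO(p,q)$. An
element of $\OO(p,q)$ has at most $2q$ eigenvalues of modulus $\ne1$, so
the latter bound is at most $3q$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:closed}]
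Apply Theorem~\ref{thm:affine} to $\Gamma=\pi_1(M)$. The subgroup
$\Gamma_1$ is the fundamental group of a closed aspherical $n$-manifold, so
\begin{equation*}
n\;=\;\cd\Gamma_1\;\le\;\cd\Delta+\cd(\Gamma_1/\Delta).
\end{equation*}
The group $\Delta$ is torsionfree and polycyclic, so $\cd\Delta$ is its
Hirsch length. This length is therefore at least $n-2k(\Gamma)$. In
signature $(p,q)$ it is at least $p+q-3q$. If $\Delta\ne1$, the last
nontrivial term of its derived series is an infinite abelian normal
subgroup of $\Gamma$.
\end{proof}

\section{Appendix: Clifford algebras and Hessians}

We prove Lemma~\ref{lem:clifford}. The Clifford product used below
resembles the curvature term in Llarull's estimate for the Dirac
operator~\cite{Llarull}. Here it serves to count dimensions.

Let $\Cl$ be the Clifford algebra of $\R^p$, with the convention
$v^2=\langle v,v\rangle$. Thus $vw=\langle v,w\rangle+v\wedge w$ for vectors
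$v,w$. Give $\Cl$ the inner product in which the $2^p$ monomials $e_T$, for
$T\subset\{1,\dots,p\}$, are orthonormal. Left multiplication by a vector
is symmetric. Left multiplication by a bivector has trace zero. Right
multiplication by $e_T$ is orthogonal.

Let $z_1,\dots,z_q\in\R^p$ be the columns of $z$, and define
\begin{align*}
\Cl^q&\xrightarrow{\ \mathcal D_z\ }\Cl\\
(\psi_1,\dots,\psi_q)&\longmapsto z_1\psi_1+\dots+z_q\psi_q .
\end{align*}
Put $\Theta:=\EE\,z^tz$. Then $\tr\Theta=\EE\|z\|_2^2$, and $I-\Theta$ is
positive definite. Consider the symmetric operators
\begin{equation*}
\mathcal G:=\EE\,\mathcal D_z^*\mathcal D_z,\qquad
\mathcal T:=(I-\Theta)\otimes1,\qquad
\mathcal B:=\mathcal G+\mathcal T
\end{equation*}
on $\Cl^q=\R^q\otimes\Cl$. The operator $\mathcal G$ is positive
semidefinite, while $\mathcal T$ and $\mathcal B$ are positive definite.
For each $T$, let $\mathcal G_T$ be the symmetric operator defined by
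\begin{equation*}
\langle\mathcal G_T\psi,\psi\rangle\;=\;
\EE\,\langle\mathcal D_z\psi,e_T\rangle^2 .
\end{equation*}
Then $\mathcal G=\sum_T\mathcal G_T$.

\begin{lemma}\label{lem:trace}
$\tr(\mathcal B^{-1}\mathcal G_\emptyset)\le\tr\Theta$.
\end{lemma}

\begin{proof}
The $(i,j)$ block of $\mathcal G$ is left multiplication by
$\Theta_{ij}+\EE\,z_i\wedge z_j$. So $\mathcal B=I+\mathcal E$, where every
block of $\mathcal E$ is left multiplication by a bivector. In particular
$\tr(\mathcal E\mathcal T)=0$. The inequality $1/t\ge2-t$ for $t>0$ gives
$\mathcal B^{-1}\ge I-\mathcal E$. Therefore
\begin{equation*}
\tr(\mathcal B^{-1}\mathcal T)\;\ge\;\tr\mathcal T\;=\;2^p(q-\tr\Theta),
\end{equation*}
and
\begin{equation*}
\tr(\mathcal B^{-1}\mathcal G)\;=\;2^pq-\tr(\mathcal B^{-1}\mathcal T)
\;\le\;2^p\tr\Theta .
\end{equation*}

Right multiplication by $e_T$ is an orthogonal map of $\Cl^q$ which
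commutes with $\mathcal B$. It conjugates $\mathcal G_\emptyset$ to
$\mathcal G_T$, because
\begin{equation*}
\langle\mathcal D_z(\psi e_T),e_T\rangle\;=\;\langle\mathcal D_z\psi,1\rangle .
\end{equation*}
Hence the $2^p$ numbers $\tr(\mathcal B^{-1}\mathcal G_T)$ are all equal.
Their sum is $\tr(\mathcal B^{-1}\mathcal G)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:clifford}]
Regard a matrix $h\in\R^{p\times q}$ as the element of $\Cl^q$ formed by its
columns $h_1,\dots,h_q$. Then
\begin{equation*}
\mathcal D_zh\;=\;\tr z^th+\sum_iz_i\wedge h_i,
\end{equation*}
and
\begin{equation*}
\Big\|\sum_iz_i\wedge h_i\Big\|^2
\;=\;\sum_{i,j}\langle z_i,z_j\rangle\langle h_i,h_j\rangle
-\tr\big((z^th)^2\big).
\end{equation*}
Taking expectations and adding $\langle\mathcal Th,h\rangle$, we find
\begin{align*}
\langle\mathcal G_\emptyset h,h\rangle&\;=\;\EE\,(\tr z^th)^2,\\
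\langle\mathcal Bh,h\rangle&\;=\;
\|h\|_2^2-\EE\,\tr\big((z^th)^2\big)+\EE\,(\tr z^th)^2 .
\end{align*}
The hypothesis of the lemma thus reads
\begin{equation*}
\langle\mathcal Bh,h\rangle\;\le\;(1+s)\,\langle\mathcal G_\emptyset h,h\rangle
\qquad\text{for }h\in W.
\end{equation*}

Choose a $\mathcal B$-orthonormal basis of $W$ and extend it to a
$\mathcal B$-orthonormal basis $(\psi^{(a)})$ of $\Cl^q$. Since
$\mathcal G_\emptyset$ is positive semidefinite,
\begin{equation*}
\frac{\dim W}{1+s}
\;\le\;\sum_a\langle\mathcal G_\emptyset\psi^{(a)},\psi^{(a)}\rangle
\;=\;\tr(\mathcal B^{-1}\mathcal G_\emptyset).
\end{equation*}
By Lemma~\ref{lem:trace}, the right side is at most $\EE\|z\|_2^2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AMS1} H.~Abels, G.~Margulis and G.~Soifer,
{\em Semigroups containing proximal linear maps,\/}
Israel J.\ Math.\ {\bf 91} (1995), 1--30.

\bibitem{AMS2} H.~Abels, G.~Margulis and G.~Soifer,
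{\em The Auslander conjecture for groups leaving a form of signature
$(n-2,2)$ invariant,\/} Israel J.\ Math.\ {\bf 148} (2005), 11--21.

\bibitem{AMS3} H.~Abels, G.~Margulis and G.~Soifer,
{\em The Auslander conjecture for dimension less than 7,\/}
arXiv:2011.12788.

\bibitem{Auslander} L.~Auslander,
{\em The structure of complete locally affine manifolds,\/}
Topology {\bf 3} (1964), suppl.~1, 131--139.

\bibitem{BCG} G.~Besson, G.~Courtois and S.~Gallot,
{\em Lemme de Schwarz r\'eel et applications g\'eom\'etriques,\/}
Acta Math.\ {\bf 183} (1999), 145--169.

\bibitem{CMW1} C.~Connell, D.~B.~McReynolds and S.~Wang,
{\em The natural flow and the critical exponent,\/} arXiv:2302.12665.

\bibitem{CMW2} C.~Connell, D.~B.~McReynolds and S.~Wang,
{\em Homological dimension of discrete subgroups in higher rank simple Lie
groups,\/} arXiv:2504.18923.

\bibitem{FG} D.~Fried and W.~Goldman,
{\em Three-dimensional affine crystallographic groups,\/}
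Adv.\ Math.\ {\bf 47} (1983), 1--49.

\bibitem{GK} W.~Goldman and Y.~Kamishima,
{\em The fundamental group of a compact flat Lorentz space form is
virtually polycyclic,\/} J.\ Differential Geom.\ {\bf 19} (1984), 233--240.

\bibitem{GL} W.~Goldman and F.~Labourie,
{\em Geodesics in Margulis spacetimes,\/}
Ergodic Theory Dynam.\ Systems {\bf 32} (2012), 643--651.

\bibitem{Hirsch} M.~Hirsch, {\em Differential Topology,\/} Springer, 1976.

\bibitem{Kapovich} M.~Kapovich,
{\em Homological dimension and critical exponent of Kleinian groups,\/}
Geom.\ Funct.\ Anal.\ {\bf 18} (2009), 2017--2054.

\bibitem{Llarull} M.~Llarull,
{\em Sharp estimates and the Dirac operator,\/}
Math.\ Ann.\ {\bf 310} (1998), 55--71.

\bibitem{Margulis} G.~Margulis,
{\em Free properly discontinuous groups of affine transformations,\/}
Dokl.\ Akad.\ Nauk SSSR {\bf 272} (1983), 785--788.

\bibitem{MilnorMorse} J.~Milnor, {\em Morse Theory,\/}
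Princeton University Press, 1963.

\bibitem{Milnor} J.~Milnor,
{\em On fundamental groups of complete affinely flat manifolds,\/}
Adv.\ Math.\ {\bf 25} (1977), 178--187.

\bibitem{Mostow} G.~D.~Mostow, {\em Self-adjoint groups,\/}
Ann.\ of Math.\ {\bf 62} (1955), 44--55.

\bibitem{Quint} J.-F.~Quint,
{\em Divergence exponentielle des sous-groupes discrets en rang
sup\'erieur,\/} Comment.\ Math.\ Helv.\ {\bf 77} (2002), 563--608.

\bibitem{Raghunathan} M.~S.~Raghunathan,
{\em Discrete Subgroups of Lie Groups,\/} Springer, 1972.

\end{thebibliography}

\end{document}
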